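\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GUE}{\mathrm{GUE}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hH}{\mathsf{H}}
\newcommand{\hp}{\mathsf{p}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\step}{\mathrm{step}}

\newtheorem{tthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Cutoff profiles of ASEP for arbitrary asymmetry]{Cutoff profiles of ASEP on a segment\\ for arbitrary asymmetry}
\author{Claude}
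\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the total-variation cutoff profile of ASEP on a segment of length $N$, at any particle density in $(0,1)$, when the bias $b=p-q\in[0,1]$ depends on $N$ in an arbitrary way. If $bN^{1/3}\to\infty$, the profile is the Tracy-Widom one found by Bufetov and Nejjar for fixed $b$, but the cutoff time needs a logarithmic correction. If $bN^{1/3}\to0$, the profile is Gaussian or belongs to a one-parameter family of Poisson profiles. If $b\asymp N^{-1/3}$, these profiles are randomized by the solution of the KPZ equation. The result includes the symmetric process, and the regime $b\asymp(\log N)/N$ in which cutoff itself was open.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega^{N,k}$ be the set of $\xi\in\{0,1\}^{[1;N]}$ with $k$ ones (particles) and $N-k$ zeros (holes), where $[1;N]=\{1,\dots,N\}$. In ASEP, a particle jumps to an empty neighboring site of $[1;N]$ at rate $p$ to the right and at rate $q=1-p$ to the left. Write $b=p-q$. Let $P^\xi_t$ be the law at time $t$ of the process started from $\xi$, let $\pi=\pi_{N,k}$ be the stationary measure, and set
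\[
d^{N,k}(t)=\max_{\xi\in\Omega^{N,k}}\|P_t^\xi-\pi\|,
\]
where $\|\mu\|$ is half the total mass of $|\mu|$. Throughout, $k/N\to\alpha\in(0,1)$. By particle-hole symmetry we assume $k\le N/2$.

For fixed $p>1/2$, Bufetov and Nejjar \cite{BN} proved that $d^{N,k}(g(k,c))\to1-F_\GUE(cf(\alpha))$, where $F_\GUE$ is the GUE Tracy-Widom distribution function and
\[
g(k,c)=\frac{(\sqrt k+\sqrt{N-k})^2+cN^{1/3}}{b},\qquad
f(\alpha)=\frac{(\alpha(1-\alpha))^{1/6}}{(\sqrt\alpha+\sqrt{1-\alpha})^{4/3}}.
\]
Here we allow $p=p_N$ to be any sequence in $[1/2,1]$. Three objects are needed to state the answer.

\emph{The cutoff time.} Let $\eps=\frac12\log(p/q)$ and $h(x)=\sum_{y\le x}(2\xi(y)-1)$. For the process started from $\xi^0=\mathbf 1_{[1;k]}$, put
\[
\rho_t(x)=\E\big[\xi_t(x)e^{\eps h_t(x-1)}\big]\big/\E\big[e^{\eps h_t(x-1)}\big].
\]
This function is explicit, since it is obtained by solving a linear heat equation (Section \ref{sec:HC}). Let $t_N$ be the last time at which
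\[
\cE_N(t):=\sum_{x=1}^N\Big[\big(\sqrt{\rho_t(x)}-\sqrt{\rho_\infty(x)}\big)^2+\big(\sqrt{1-\rho_t(x)}-\sqrt{1-\rho_\infty(x)}\big)^2\Big]
\]
equals $1$. We write $\gamma=1-2\sqrt{pq}\cos(\pi/N)$ for the spectral gap.

\emph{The limit measures.} For $w\ge0$, let $\mu^0_w$ be the normal law with mean $2w$ and variance $1$. For $\theta\in(0,1)$, let $\mu_w^\theta$ be the law of the Poisson process on $(0,\infty)$ with intensity $1+w\kappa_\theta y^{-(1+\theta)/2}$, where $\kappa_\theta>0$ is fixed by
\[
\int_0^\infty\Big(\sqrt{1+\kappa_\theta y^{-(1+\theta)/2}}-1\Big)^2dy=1 .
\]

\emph{The KPZ factor.} Let $\mathcal Z$ solve the stochastic heat equation $\partial_\tau\mathcal Z=\frac12\partial_x^2\mathcal Z+\mathcal Z\dot B$, with space-time white noise $\dot B$ and $\mathcal Z(0,\cdot)=\delta_0$. Put $\cW_\tau=\sqrt{2\pi\tau}\,\mathcal Z(\tau,0)$ for $\tau>0$, and $\cW_0=1$.

Our main results are the following two theorems. Every sequence $p_N$ has a subsequence to which one of them applies.

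\begin{tthm}\label{weak}
Assume that $bN^{1/3}\to\beta\in[0,\infty)$ and $bN/\log N\to\lambda\in[0,\infty]$. Set
\[
\theta=\max\Bigg(0,\frac{\sqrt{1-\alpha}-\sqrt{\alpha+1/(2\lambda)}}{\sqrt{1-\alpha}+\sqrt{\alpha+1/(2\lambda)}}\Bigg),\qquad
\tau=\frac{16\beta^3\alpha(1-\alpha)}{(\sqrt\alpha+\sqrt{1-\alpha})^2},
\]
with $\theta=0$ if $\lambda=0$. Then for all $c\in\R$
\[
\lim_{N\to\infty}d^{N,k}\Big(t_N+\frac{c}{(1-\theta^2)\gamma}\Big)=\Big\|\E\big[\mu^\theta_{e^{-c}\cW_\tau}\big]-\mu_0^\theta\Big\|.
\]
Moreover,
\begin{equation}\label{tN}
t_N\sim\frac{2bN+\log N}{2\gamma}\ \text{ if }\theta=0,\qquad
t_N\sim\frac1b\bigg(\sqrt{k+\frac{\log N}{2b}}+\sqrt{N-k}\bigg)^2\ \text{ if }\theta>0 .
\end{equation}
\end{tthm}

\begin{tthm}\label{strong}
Assume that $bN^{1/3}\to\infty$. Set $\theta_N=\frac{\sqrt{N-k}-\sqrt k}{\sqrt{N-k}+\sqrt k}$ and $\Lambda_N=\min(1+\log\frac1b,\frac1{\theta_N})$. Then for all $c\in\R$
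\[
\lim_{N\to\infty}d^{N,k}\Big(g(k,c)-\frac{\log(1/b)}{(1+\theta_N)b^2}+\frac{\log\Lambda_N}{b^2}\Big)=1-F_\GUE(cf(\alpha)).
\]
\end{tthm}

Theorem \ref{weak} is proven in Section \ref{sec:weak} and Theorem \ref{strong} in Section \ref{sec:strong}. Both use Theorem \ref{core}, whose proof is postponed to Section \ref{sec:core}.

When $\beta=\theta=0$, the profile in Theorem \ref{weak} is $2\Phi(e^{-c})-1$, with $\Phi$ the standard normal distribution function. This includes $p=1/2$, for which
\begin{equation}\label{ssep}
t_N=\frac{N^2}{\pi^2}\log\frac{N\sin^2(\pi\alpha)}{2\pi^2\alpha(1-\alpha)}+o(N^2).
\end{equation}
The Poisson profiles appear exactly when $\alpha<1/2$ and $\lambda>1/(2-4\alpha)$.

The concluding remark of \cite{BN} suggests that the Tracy-Widom profile persists whenever $bN^{1/3}\to\infty$. Theorem \ref{strong} confirms this and shows that the centering has to change. The time $g(k,c)$ is correct if and only if $bN^{1/3}/\log N\to\infty$. If $1\ll bN^{1/3}\ll\log N$, then $d^{N,k}(g(k,c))\to0$ for every $c$.

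\subsection{Historic overview}

For fixed $p>1/2$, the order of the mixing time was found by Benjamini-Berger-Hoffman-Mossel \cite{BBHM}, cutoff by Labb\'e-Lacoin \cite{LL19}, and the profile in \cite{BN}. Profiles were then obtained for the multi-species process by Zhang \cite{Zh}, for one open boundary by He-Schmid \cite{HS}, and for other initial data by Henriquez Bernal-Nejjar \cite{HN}. In all of these works $p$ is fixed.

For $p=1/2$, cutoff on the segment is due to Lacoin \cite{La1}, following Wilson \cite{Wi}; see Hermon-Kozma-Salez \cite{HKS} for more general graphs. Gaussian profiles were obtained on the circle by Lacoin \cite{La2}, on tori of dimension at least two by Chen \cite{Ch}, and with reservoirs by Gon\c calves-Jara-Marinho-Menezes \cite{GJMM}.

For $b\to0$, Levin-Peres \cite{LP} found the order of the mixing time. The closest earlier work is that of Labb\'e-Lacoin \cite{LL20}, who proved cutoff and \eqref{tN} for $\lambda=0$ and $\lambda=\infty$. They left $\lambda\in(0,\infty)$ open and stated a conjecture for it at vanishing density. Theorem \ref{weak} settles this regime at positive density, and formally setting $\alpha=0$ in \eqref{tN} gives their conjectured expression. To our knowledge, no cutoff profile was known for $0<b\to0$.

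\subsection{Our tools and further questions}

The main new step is Theorem \ref{core}. It says that near the mixing time the process is close in total variation to a conditioned product measure, which is read off from G\"artner's Hopf-Cole transform \cite{Ga}. Its proof combines two known ideas. One is the computation behind the relative entropy method of Yau \cite{Ya}, in the form given by Jara-Menezes \cite{JM}, which we use in $L^1$. The other is the study of the area between two coupled height functions, as in \cite{La1,La2,LL20}. We add an energy estimate which makes a priori bounds on the height difference unnecessary.

The only input from integrable probability is the one-point law of ASEP with step initial data. We use the identity and the operator method of Borodin-Olshanski \cite{BO}, and the formula of \cite{ACQ,SS} in the form given in \cite{BG}. For large $b$ we also use the idea of \cite{BN} to randomize the initial configuration by Mallows measures; see also \cite{BB}.

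We do not treat $k/N\to0$, so the conjecture of \cite{LL20} at vanishing density remains open. We do not treat the multi-species process either.

\section{Preliminaries}

We write $C$ and $c_0$ for positive constants that do not depend on $N$ and may change from line to line. We omit integer parts and pass to subsequences freely. Put
\[
Q=q/p=e^{-2\eps},\qquad x_0=N-k,\qquad \ell=\min(N,1/\eps).
\]
We may assume that $q\ge N^{-3}$, because raising a smaller $q$ to $N^{-3}$ changes $\pi$, and the law of the process up to time $O(N)$, by $o(1)$. We may also assume that $p>1/2$. Indeed, $d^{N,k}(t)$ and $\cE_N(t)$ are continuous in $p$ at $1/2$, uniformly in $t$, and by \eqref{smallE} below a change of $o(1)$ in $\cE_N$ moves $t_N$ by $o(1/\gamma)$.

\subsection{Height functions and coupling}

We order configurations by their height functions $h$. The highest one is $\xi^0$ and the lowest one is $\xi^1=\mathbf 1_{(x_0;N]}$. A peak of $h$ flips down at rate $p$, and a valley flips up at rate $q$.

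We couple all processes as in \cite{La1,LL20}. Each pair $(x,y)$ carries two independent Poisson clocks, of rates $p$ and $q$. The first flips a peak and the second flips a valley located at $x$ with height $y$. This coupling preserves the order. It also does so for two processes on nested segments, provided that they stay ordered at the ends of the smaller one.

\subsection{The Hopf-Cole transform}\label{sec:HC}

Let $A=(e^{2\eps k}-1)/(e^{2\eps N}-1)$ and
\[
Z(x)=\frac{e^{\eps h(x)}}{\sqrt{A(1-A)}},\qquad \hH z(x)=\sqrt{pq}\,\big(z(x+1)+z(x-1)\big)-z(x).
\]
Checking the four local configurations shows that the generator $\cL$ satisfies $\cL Z(x)=\hH Z(x)$ for $0<x<N$. Hence $z_t=\E Z_t$ solves $\partial_tz=\hH z$ with fixed values at $0$ and $N$. We call any such $z$ a \emph{profile}. For any function $z$, put
\[
z^+(x)=\frac{z(x)-e^{-\eps}z(x-1)}{2\sinh\eps},\qquad z^-(x)=z(x-1)-z^+(x).
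\]
Then $Z^+(x)=\xi(x)Z(x-1)$, so $z^\pm\ge0$ for every profile. The stationary profile is
\[
a(x)=\Big(\frac A{1-A}\Big)^{1/2}e^{\eps x}+\Big(\frac{1-A}A\Big)^{1/2}e^{-\eps x},
\]
and $a^+(x),a^-(x)$ are the two terms of $a(x-1)$. Let $Z^0,Z^1$ be the transforms of $\xi^0,\xi^1$. Since $A\le e^{-2\eps x_0}$, $A\asymp e^{-2\eps x_0}$ and $1-A\asymp1$, we have
\begin{equation}\label{afacts}
a^+a^-=1,\quad a(x)\asymp e^{\eps|x-x_0|},\quad Z\ge Z^1\ge \frac a2\ge1,\quad 0\le a-Z^1\le Ce^{-\eps|x-x_0|}.
\end{equation}
Also $Z^0(k)\asymp e^{\eps N}$. If $\eps N\to\infty$, then $Z^0(k)\sim e^{\eps N}$ and $A\sim e^{-2\eps x_0}$.

The bounds $\pi(\xi(x)=1)\le a^+(x)/Z^1(x-1)$ and $\pi(\xi(x)=0)\le a^-(x)/Z^1(x-1)$ give, for all values of $N,k,n$,
\begin{equation}\label{tail}
\pi_{N,k}\big(\text{a particle in }[1;N-k-n]\text{ or a hole in }(N-k+n;N]\big)\le\frac{2Q^n}{1-Q}.
\end{equation}

We always write $z=a+u$, so that $u$ vanishes at $0$ and $N$. Let $\hp_t(x-y)$ be the kernel of $e^{t\hH}$ on $\Z$. Let $\hp^D_t(x,y)$ be its Dirichlet version on $[0;N]$, and $G=\int_0^\infty\hp^D_t\,dt$. The functions $Z^0$ and $Z^1$ each have one corner, so
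\begin{equation}\label{green}
Z^0-a=bZ^0(k)\,G(\cdot,k),\qquad a-Z^1=be^{-\eps N}Z^0(k)\,G(\cdot,x_0).
\end{equation}
Let $a+U_t$ be the profile started from $\xi^0$. Let $Z^\step_t$ be the transform of ASEP on $\Z$ started from $\mathbf 1_{\Z_{\le k}}$, normalized so that $Z_0^\step=Z^0$ on $[0;N]$, and let $Y_t=\E Z_t^\step$. Then
\begin{equation}\label{UY}
U_t(x)=bZ^0(k)\int_t^\infty\hp^D_v(x,k)\,dv\ \le\ Y_t(x)=bZ^0(k)\int_t^\infty\hp_v(x-k)\,dv .
\end{equation}
Every profile satisfies $|u_t|\le2Y_t$, since $|u_0|\le2Z^0$. By monotonicity and \eqref{UY}, the process $Z^0_t$ started from $\xi^0$ satisfies
\begin{equation}\label{compare}
Z^0_t\ge Z_t^\step,\qquad \E\big[Z_t^0-Z_t^\step\big]\le a\qquad\text{on }[0;N].
\end{equation}

Finally, for two coupled processes the function $D=|Z-Z'|$ satisfies
\begin{equation}\label{kato}
\cL D(x)\le\hH D(x).
\end{equation}
Indeed, if $h(x)\ne h'(x)$, then $Z-Z'$ has the same weak sign at $x-1,x,x+1$ and keeps it after a flip at $x$, so equality holds. If $h(x)=h'(x)$, inspection gives $\cL D(x)=|\hH(Z-Z')(x)|\le\hH D(x)$.

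\subsection{Product measures}

For a profile $z$ at a given time, put $\rho_x=z^+(x)/z(x-1)$ and $\chi_x=\rho_x(1-\rho_x)$. For $z=a+U_t$ this is the function $\rho_t$ of the introduction. Let $\bar\nu[z]$ be the product Bernoulli measure with these densities, and let $\nu[z]$ be $\bar\nu[z]$ conditioned on having $k$ particles. Then $\nu[a]=\pi$.

We have $z(x)/z(x-1)=\bar\nu[z]\big(e^{\eps(2\xi(x)-1)}\big)$. Taking logarithms and summing over $x$ gives, for $\eps\le1$,
\begin{equation}\label{mean}
\sum_x\rho_x=k+O\Big(\eps\sum_x\chi_x\Big).
\end{equation}
Let $J_x=p\rho_x(1-\rho_{x+1})-q\rho_{x+1}(1-\rho_x)$, with $J_0=J_N=0$. From $\sqrt{pq}\,z(x)/z(x-1)=q+b\rho_x$ we get
\begin{equation}\label{current}
\partial_t\log z(x)=-\frac{bJ_x}{q+b\rho_x}.
\end{equation}
Since $\partial_tU\le0$, the profile $a+U_t$ has $J_x\ge0$ for all $x$. This says exactly that \emph{the density of $\nu[a+U_t]$ with respect to $\pi$ is increasing}.

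We will use the classical local limit theorem for a sum $S$ of independent Bernoulli variables with variance $v$: uniformly in the integer $n$,
\begin{equation}\label{llt}
\Pb(S=n)=(2\pi v)^{-1/2}e^{-(n-\E S)^2/2v}+O(1/v).
\end{equation}

\subsection{Heat kernel estimates}

In this subsection $\eps\to0$. Let $\omega(\phi)=1-\cosh\phi/\cosh\eps$, so that $e^{\phi x-\omega(\phi)t}$ solves the heat equation on $\Z$. Put
\[
I(t,j)=\max_\phi\big(\phi j+\omega(\phi)t\big),
\]
and let $\phi(t,j)$ be the maximizer. Then $I$ is convex, $\partial_jI=\phi$, $\partial_tI=\omega(\phi)$ and $\sinh\phi=(j/t)\cosh\eps$. For $|j|\le r=bt$, a Taylor expansion gives
\begin{equation}\label{Iexp}
I(t,j)=\frac\eps2\Big(r+\frac{j^2}r\Big)-\frac{\eps^3r}{24}\Big(1-\frac{j^2}{r^2}\Big)^2+O(\eps^5r).
\end{equation}
The function $\hp_t(j)e^{\phi j+\omega(\phi)t}$ is the law of a continuous time random walk with drift. The local limit theorem for this walk gives
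\begin{equation}\label{kernel}
\hp_t(j)\le Ct^{-1/2}e^{-\phi j-\omega(\phi)t}\quad(|\phi|\le1),\qquad
\hp_t(j)\sim\frac{e^{-I(t,j)}}{\sqrt{2\pi t}}\quad(t\to\infty,\ j=o(t)).
\end{equation}
If $\eps^2t\to\infty$ and $|j|\le(1-c_0)\eps t$, dominated convergence then gives
\begin{equation}\label{intkernel}
\int_t^\infty\hp_v(j)\,dv\sim\frac{\hp_t(j)}{\omega(\phi(t,j))}.
\end{equation}

\begin{lem}\label{heat}
Let $z=a+u$ be a profile.
\begin{enumerate}
\item[(a)] Suppose that $|u_{t-\ell^2}|\le\eps\ell\,\Psi$, where $|\nabla\log\Psi|\le C/\ell$. Then $|\nabla^iu_t|\le C\eps\ell^{1-i}\Psi$ for $i=0,1,2$. In particular $|u_t^\pm|+\ell|\nabla u_t^\pm|\le C\Psi$.
\item[(b)] We have $\hp_v^D(x,y)z_t(y)\le C\min(1,\eps+v^{-1/2})\,z_{t+v}(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), extend $u$ to $\Z$ by odd reflections and use the standard bound
\[
\sum_y|\nabla^i\hp_{\ell^2}(y)|e^{C|y|/\ell}\le C\ell^{-i}.
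\]

For (b), let $\varphi(y')=z_t(y)e^{-\eps|y'-y|}$. Since $|\nabla\log z_t|\le\eps$, we have $\varphi\le z_t$. Also, $\varphi$ lies below the stationary solutions $z_t(y)e^{\pm\eps(y'-y)}$, so the evolution of $\varphi$ on $\Z$ stays below $z$ at $0$ and at $N$. By the maximum principle, $\sum_{y'}\hp_v(x-y')\varphi(y')\le z_{t+v}(x)$.

By unimodality and the local limit theorem, at least $c_0\max(1,\min(1/\eps,\sqrt v))$ points $y'$ with $|y'-y|\le1/\eps$ satisfy $\hp_v(x-y')\ge c_0\hp_v(x-y)$. This proves (b).
\end{proof}

\subsection{ASEP with step initial data}

For $j\ge0$, let $\cN$ be the number of particles of the step process to the right of $k+j$ at time $t$. Thus $Z_t^\step(k+j)=Z^0(k)e^{-\eps j}Q^{\cN}$. Let $\mathsf J$ be the Jacobi operator on $\ell^2(\Z_{\ge0})$ with diagonal entries $2n+j+1$ and off-diagonal entries $\sqrt{(n+1)(n+j+1)}$. Let $\mathsf K$ be its spectral projection onto $(r,\infty)$, where $r=bt$. This is the discrete Laguerre kernel.

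\begin{tthm}[\cite{BO}, Theorem 10.2]\label{BOthm}
For $\zeta>0$ and $\varphi(n)=\zeta Q^n/(1+\zeta Q^n)$,
\[
\E\prod_{i\ge0}\frac1{1+\zeta Q^{\cN+i}}=\det(1-\varphi\mathsf K)_{\ell^2(\Z_{\ge0})}.
\]
\end{tthm}

We need the following consequence. It is known in various special cases \cite{TW,ACQ,SS,BO}, but we need it for every sequence $p_N$. Put
\[
n_*=\frac{(r-j)^2}{4r},\qquad \sigma^3=\frac r{16}\Big(1-\frac{j^2}{r^2}\Big)^2,\qquad X=\frac{Q^{\cN-n_*}}{1-Q},
\]
and note that $\eps j+2\eps n_*=\frac\eps2(r+j^2/r)$.

\begin{prop}\label{stepprop}
Let $r\asymp N$, $0\le j\le(1-c_0)r$ and $\eps N\to\infty$.
\begin{enumerate}
\item[(a)] If $16(\eps\sigma)^3\to\tau\in[0,\infty)$, then $X/\E X\to\cW_\tau$ in law.
\item[(b)] If $\eps\sigma\to\infty$, then the law of $(\log X)/(2\eps\sigma)$ converges to $F_\GUE$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S(\eps')=\sum_ne^{2\eps'(n_*-n)}\mathsf K(n,n)$. The first order in $\zeta$ of Theorem \ref{BOthm} gives $S(\eps)=\E X$, and $\E X$ is computed by \eqref{UY}. Since $\mathsf K$ depends only on $r$ and $j$, we may vary $\eps$ in this identity. By \eqref{Iexp}--\eqref{intkernel},
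\begin{equation}\label{trace}
S(\eps')\sim\frac{e^{\tau'/24}}{\sqrt{2\pi\tau'}},\qquad \tau'=16(\eps'\sigma)^3,\qquad\text{whenever }N^{-1}\ll\eps'\le CN^{-1/3}.
\end{equation}
For $\zeta=vQ^{-n_*}$, the product in Theorem \ref{BOthm} lies between $e^{-vX}$ and $(1+vX)^{-1}$. If $Q\to1$, it equals $e^{-vX}+o(1)$, uniformly in the value of $vX$.

Suppose first that $\tau=0$, and take $\zeta=vQ^{-n_*}/S(\eps)$. From $\det(1-\varphi\mathsf K)\le e^{-\operatorname{Tr}\varphi\mathsf K}$ and Jensen's inequality,
\[
e^{-v}\le\E e^{-vX/\E X}\le\exp\big(-v+v^2S(2\eps)/S(\eps)^2\big).
\]
The right-hand side tends to $e^{-v}$ by \eqref{trace}.

In the other cases, embed $\ell^2(\Z_{\ge0})$ into $L^2(\R)$ by step functions of $y=(n_*-n)/\sigma$. We have $(\sqrt{n_*}+\sqrt{n_*+j})^2=r$ and $\sigma^3=n_*(n_*+j)/r$. A Taylor expansion shows that $\sigma^2(n_*(n_*+j))^{-1/2}(\mathsf J-r)$, applied to the discretization of $\psi\in C_c^\infty(\R)$, converges in $L^2$ to $\psi''-y\psi$. These functions form a core for the Airy operator, which has no eigenvalues. So the resolvents converge strongly, and $\mathsf K$ converges strongly to the Airy kernel $K_{\rm Ai}$.

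Let $2\eps'\sigma\to\cc>0$. By \eqref{trace}, the trace of $e^{\eps'(n_*-n)}\mathsf Ke^{\eps'(n_*-n)}$ tends to
\[
\frac{e^{\cc^3/12}}{2\sqrt\pi\,\cc^{3/2}}=\int_\R e^{\cc y}K_{\rm Ai}(y,y)\,dy .
\]
Positive operators that converge weakly, with converging traces, converge in trace norm \cite[Chapter 2]{Si}. Hence $\det(1-\varphi\mathsf K)$ converges to the corresponding Airy determinant whenever $\varphi$ converges almost everywhere and $\varphi\le Ce^{2\eps'(n_*-n)}$.

For (a), take $\eps'=\eps$ and $\zeta=vQ^{-n_*}$, and use \cite[Theorem 2.1]{BG}: for $\tau=2\cc^3$,
\[
\det\Big(1-\frac{ve^{\cc y}}{1+ve^{\cc y}}K_{\rm Ai}\Big)=\E\exp\big(-ve^{\tau/24}\mathcal Z(\tau,0)\big).
\]
For (b), take $2\eps'\sigma=1$ and $\zeta=Q^{\sigma y_0-n_*}$. Then $\varphi\to\mathbf 1_{y>y_0}$, so the determinant tends to $F_\GUE(y_0)$. The two bounds on the product give the claim.
\end{proof}

\section{Gaussian, Poisson and KPZ profiles}\label{sec:weak}

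This section proves Theorem \ref{weak}. In it we assume only that $b\le N^{-1/3}\log^2N$. Put
\[
s=\ell^2\sqrt{\log N},\qquad R=\frac{\log\ell}{2\eps},\qquad x_*=x_0-R .
\]
When $R<x_0$, the point $x_*$ is roughly where the leftmost particle sits in equilibrium, and $a(x_*)\asymp\sqrt\ell$. We rely on the following result, proven in Section \ref{sec:core}.

\begin{tthm}\label{core}
Fix $\vartheta\in(0,1)$ and $K\ge1$, and put $L=\log^KN$. Let $\eps\le N^{-1/4}$ and $2s\le T\le L\ell^2$. Let $z=a+u$ be the profile started from $\xi\in\Omega^{N,k}$. Assume that $|u_t|\le\eps\ell\,\bar U_t$ for $t\in[T-2s,T]$, where
\[
\bar U_t(x)=L\ell^{-1/2}e^{-\phi(x-x_*)+\gamma'(T-t)}+N^{-1}a(x)^\vartheta
\]
and one of the following holds:
\begin{enumerate}
\item[(I)] $\eps N\le\frac14\log N$, $\phi=0$ and $\gamma'=\gamma$;
\item[(II)] $\eps N>\frac14\log N$, $0\le\phi\le\vartheta\eps$ and $\gamma'=\omega(\phi)$.
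\end{enumerate}
Then $\|P_T^\xi-\nu[z_T]\|\to0$.
\end{tthm}

\subsection{Hellinger transforms}\label{sec:hell}

Let $\rho^a,\chi^a$ correspond to the stationary profile, so that $\chi^a_x=a(x-1)^{-2}$ and $\sum_x\chi_x^a\asymp\ell$. For a profile $z=a+u$,
\begin{equation}\label{delta}
\delta_x:=\rho_x-\rho_x^a=\frac{u^+(x)a^-(x)-u^-(x)a^+(x)}{a(x-1)z(x-1)}=\frac{a(x)}{z(x-1)}\,\frac{(u/a)(x)-(u/a)(x-1)}{2\sinh\eps}.
\end{equation}
Given profiles $z^1,\dots,z^m$ and weights $v_i\ge0$ with sum $1$, put
\[
\Delta_x=1-\prod_i(\rho^i_x)^{v_i}-\prod_i(1-\rho^i_x)^{v_i}.
\]
Elementary estimates give
\begin{equation}\label{Delta}
0\le\Delta_x\le C\max_i\min\Big(|\delta^i_x|,\frac{(\delta_x^i)^2}{\chi^a_x}\Big),\qquad
\Delta_x=\frac{\operatorname{Var}_v(\delta_x)+o(\max_i(\delta^i_x)^2)}{2\chi_x^a},
\end{equation}
the second one when all $\delta^i_x/\chi^a_x\to0$. For the pair $(a,z)$ with equal weights, write $\cE(z)=2\sum_x\Delta_x$. Then $\cE_N(t)=\cE(a+U_t)$, and in this case the upper bound in \eqref{Delta} is sharp up to a constant.

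\begin{lem}\label{hell}
Assume that $\sum_x|\delta_x^i|=o(\ell)$ for all $i$. Let $\mu_1,\dots,\mu_m$ be probability measures, and assume that for all weights $v$ we have $\max_x\Delta_x\to0$ and
\[
\exp\Big(-\sum_x\Delta_x\Big)\to\int\prod_i(d\mu_i)^{v_i}>0.
\]
Then $\|\sum_i\zeta_i\nu[z^i]\|\to\|\sum_i\zeta_i\mu_i\|$ for all real $\zeta_i$.
\end{lem}

\begin{proof}
The measure $\prod_i\bar\nu[z^i]^{v_i}$ equals $\prod_x(1-\Delta_x)$ times a product Bernoulli measure with densities $\sum_iv_i\rho_x^i+O(\Delta_x)$. Under this last measure, and under each $\bar\nu[z^i]$, the number of particles has mean $k+O(1)$ by \eqref{mean}, and variance $(1+o(1))\sum_x\chi^a_x$. By \eqref{llt}, all these measures give asymptotically equal mass to $\Omega^{N,k}$. Therefore
\[
\sum_\xi\prod_i\nu[z^i](\xi)^{v_i}\sim\prod_x(1-\Delta_x)\to\int\prod_i(d\mu_i)^{v_i}.
\]
By a theorem of Le Cam \cite[Chapter 3]{LY}, convergence of these Hellinger transforms for all $v$ implies convergence of the integral of every continuous, positively homogeneous function of the $m$ densities. Apply this to $y\mapsto|\sum_i\zeta_iy_i|$.
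\end{proof}

For $\mu_i=\mu^0_{w_i}$, the Hellinger transform is $\exp(-2\operatorname{Var}_v(w))$. For Poisson processes with intensities $\lambda_i$, it is $\exp\big(-\int(\sum_iv_i\lambda_i-\prod_i\lambda_i^{v_i})\big)$.

\subsection{Small bias}

\begin{proof}[Proof of Theorem \ref{weak} when $\eps N\le\frac14\log N$]
Here $\theta=\tau=0$, $N/\ell\le\log N$, $\gamma\asymp\ell^{-2}$ and $a\le CN^{1/4}$. Let $\varphi_1(x)=\sqrt{2/N}\sin(\pi x/N)$. By \eqref{green},
\[
\|U_0\|_2\asymp\eps e^{\eps N}\ell^{3/2},\qquad\langle U_0,\varphi_1\rangle=bZ^0(k)\varphi_1(k)/\gamma\asymp\eps e^{\eps N}\ell^2N^{-1/2}.
\]
So, up to powers of $\log N$, the norm $\|U_t\|_2$ equals $e^{-\gamma t}\|U_0\|_2$, which equals $\eps\ell\,N^{1/2}e^{\eps N-\gamma t}$. Again by \eqref{green}, every profile satisfies
\begin{equation}\label{sandwich}
-e^{-\eps N}U_t(N-x)\le u_t(x)\le U_t(x).
\end{equation}
In particular $\|u_t\|_\infty\le C\ell^{-1/2}\|U_{t-\ell^2}\|_2$.

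Let $\gamma t\ge\eps N+\frac13\log N$. Then $|u_t^\pm|\le N^{-1/3+o(1)}$ by Lemma \ref{heat}(a), so $\delta_x/\chi_x^a\to0$ uniformly. Summation by parts gives
\[
\langle u,-\hH u\rangle=\sqrt{pq}\sum_xa(x)a(x-1)\big((u/a)(x)-(u/a)(x-1)\big)^2 .
\]
By \eqref{delta} and \eqref{Delta}, we get $\cE(z_t)\sim\langle u_t,-\hH u_t\rangle/(8\eps^2)$. For fixed $\delta>0$, the eigenvalues above $(1+\delta)\gamma$ contribute at most $C\gamma e^{-2(1+\delta)\gamma t}\|U_0\|_2^2=o(\gamma\|U_t\|^2_2)$ to $\langle u_t,-\hH u_t\rangle$. Hence
\begin{equation}\label{smallE}
\cE(z_t)=\frac\gamma{8\eps^2}\big(\|u_t\|_2^2+o(\|U_t\|_2^2)\big),\qquad \cE_N(t+c/\gamma)\sim e^{-2c}\cE_N(t),
\end{equation}
the second statement holding when both times are in the range considered. It follows that $\gamma t_N=\eps N+\frac12\log N+O(\log\log N)$, which is \eqref{tN}. When $\eps N$ is bounded, only the mode $\varphi_1$ contributes, and this gives \eqref{ssep}.

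Let $T=t_N+c/\gamma$. We have $\|u_T\|_2\le(1+o(1))\|U_T\|_2$. If $\eps N\to\infty$, this is immediate from \eqref{sandwich}. If $\eps N$ is bounded, pair \eqref{sandwich} with $\varphi_1$. So for any sequence of initial configurations we may assume that $\cE(z_T)\to w^2$ with $0\le w\le e^{-c}$, and $w=e^{-c}$ for $\xi^0$.

The above bound on $\|u_t\|_\infty$ verifies the hypothesis of Theorem \ref{core}, case (I). Together with Lemma \ref{hell}, this gives $\|P_T^\xi-\pi\|\to\|\mu^0_w-\mu^0_0\|=2\Phi(w)-1$.
\end{proof}

\subsection{The cutoff time for larger bias}

From now on $\eps N>\frac14\log N$, so $\ell=1/\eps$ and $R\le2N$. Fix $\vartheta\in((1+\alpha)^{-1},1)$. For $(1+\alpha)N\le bt\le CN$ and $x\in[0;N]$ we have $|\phi(t,x-k)|\le(\vartheta-c_0)\eps$. By \eqref{UY} and \eqref{intkernel},
\begin{equation}\label{Yasy}
Y_t(x)\sim\frac{\eps\,e^{\eps N-I(t,x-k)}}{\omega(\phi(t,x-k))\sqrt{2\pi t}} .
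\end{equation}
For these $t$ and for $x,y\in[k/2;N-k/2]$, the method of images gives $\hp^D_t(x,y)\sim\hp_t(x-y)$, with relative error $O(e^{-c_0\eps N})$. In particular $U_t(x)\sim Y_t(x)$ there.

We will repeatedly use the following observation. Let $u$ and $\Psi$ be as in Lemma \ref{heat}(a). Then $|\delta_x|\le C\Psi/a$ by \eqref{delta}. Suppose in addition that $\Psi(x)=o(a(x))$ and that $u_t(x+i)=u_*e^{-\theta\eps i}+o(\Psi(x))$ for $|i|\le\ell$. The bound on $\nabla^2u$ allows us to differentiate this relation. So $u^\pm_t(x)=\frac{1\mp\theta}2u_*+o(\Psi(x))$, and
\begin{equation}\label{deltaasy}
\delta_x=\frac{u_*}a\cdot\frac{(1-\theta)a^--(1+\theta)a^+}{2a}+o\Big(\frac\Psi a\Big).
\end{equation}

Put $\bar x=\max(k,x_*)$, $j=\bar x-k$ and $M(t)=\sqrt\ell\,Y_t(\bar x)$. Note that $a(\bar x)\le C\sqrt\ell$, and that either $\bar x=x_*$ or $\phi(t,j)=0$.

\begin{lem}\label{time}
The asymptotics \eqref{tN} hold, and $\phi(t_N,j)/\eps\to\theta$. Moreover $(\log N)^{-C}\le M(t_N)\le C$, and $M(t_N)\to0$ if $\theta=0$.
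\end{lem}

\begin{proof}
The function $M$ is decreasing, and $-\partial_t\log M\asymp\ell^{-2}$ in the range of \eqref{Yasy}. By \eqref{Yasy} and \eqref{Iexp}, the time $t'$ with $M(t')=1$ satisfies
\[
bt'\sim N+R+\sqrt{(N+R)^2-j^2},\qquad j=(N-2k-R)_+ .
\]
This gives \eqref{tN} for $t'$, and $\phi'/\eps\to\theta$ for $\phi'=\phi(t',j)$.

For $t\ge t'-\ell^2$, the first bound in \eqref{kernel} gives
\[
Y_t(x)\le C\ell^{-1/2}e^{-\phi'(x-\bar x)-\omega(\phi')(t-t')}.
\]
By \eqref{Delta}, for $t\ge t'$ we obtain
\[
\cE_N(t)\le C\sum_x\min(Y_{t-\ell^2}/a,\,Y_{t-\ell^2}^2)\le Ce^{-\omega(\phi')(t-t')}\log N .
\]

Conversely, let $t=t'+O(\ell^2\log\log N)$ and apply \eqref{deltaasy} to $U_t$ just to the right of $\bar x$. If $\theta>0$, each site of $[\bar x;\bar x+\ell]$ contributes at least $c_0\ell^{-1}\min(M(t),M(t)^2)$ to $\cE_N(t)$. If $\theta=0$, the same holds for each site of $[\bar x;\bar x+K\ell]$ at distance more than $\ell$ from $x_0$, for any fixed $K$ and with $c_0$ independent of $K$.

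These two bounds show that $-C\le(t_N-t')/\ell^2\le C\log\log N$, and they give the claims on $M(t_N)$.
\end{proof}

\subsection{Amplitudes}

Write $\phi=\phi(t_N,j)$, $M=M(t_N)$ and $Y=Y_{t_N}$. Note that $\omega(\phi)\sim(1-\theta^2)\gamma$. Given a time $T$, put
\[
m_t(x)=M\ell^{-1/2}e^{-\phi(x-\bar x)+\omega(\phi)(T-t)},\qquad \hat Y_t=Y_{t_N+t-T}+N^{-2}a^\vartheta .
\]
By \eqref{Yasy} and the convexity of $I$, we have $Y_{t_N+t-T}\le Cm_t$ for $t\in[T-2s,T]$. Since $\partial_j^2I\asymp1/t$, we also have
\begin{equation}\label{gaussdecay}
Y(x)\le Cm_T(x)e^{-c_0(x-\bar x)^2/t_N}.
\end{equation}
We say that a sequence of profiles has \emph{amplitude} $w\ge0$ at time $T$ if the following two conditions hold.
\begin{enumerate}
\item[(A1)] $|u_t|\le C\hat Y_t$ for $t\in[T-2s,T]$.
\item[(A2)] $u_T=wY+o(\hat Y_T)$, uniformly on every sequence of sets on which $x-\bar x=o(N)$ and $a(x)=O(\sqrt\ell)$.
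\end{enumerate}
Condition (A1) implies the bound on $u$ required in case (II) of Theorem \ref{core}. The stationary profile has amplitude $0$.

\begin{lem}\label{limit}
Let $z^1,\dots,z^m$ be evaluated at times at which they have amplitudes $w_1,\dots,w_m$. Then $\|\sum_i\zeta_i\nu[z^i]\|\to\|\sum_i\zeta_i\mu^\theta_{w_i}\|$ for all real $\zeta_i$. If $\eps N\ge\log^{31}N$, then $M\asymp\Lambda_N^{-1/2}$.
\end{lem}

\begin{proof}
We verify the hypotheses of Lemma \ref{hell}. Write $\hat Y=\hat Y_T$. We have $|\delta^i_x|\le C\hat Y/a$, whose sum over $x$ is $O(\sqrt\ell)$, and $\Delta_x\le C\min(\hat Y/a,\hat Y^2)$. On the sets in (A2), formula \eqref{deltaasy} holds with $u_*=w_iY(x)$ and $\Psi=\hat Y$. By \eqref{Yasy}, the profile $a+U$ has amplitude $1$ at time $t_N$.

\emph{The case $\theta>0$.} Here $\bar x=x_*$. For $x=x_*-\ell y$ with $y$ bounded,
\[
\ell\rho^i_x=e^{-2y}+\tfrac{1-\theta}2w_iMe^{-(1-\theta)y}+o(1).
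\]
The sites with $|y|>K$ contribute at most $Ce^{-c_0K}+o(1)$ to $\sum_x\Delta_x$. After the substitution $y'=e^{-2y}/2$, the sum $\sum_x\Delta_x$ is therefore asymptotic to the Poisson exponent for the intensities $1+w_i\kappa\,y'^{-(1+\theta)/2}$, where $\kappa=\frac{1-\theta}22^{-(1+\theta)/2}M$. The normalization $\cE_N(t_N)=1$ forces $\kappa\to\kappa_\theta$. In particular $M\asymp1\asymp\Lambda_N$.

\emph{The case $\theta=0$.} Here $M\to0$. The sites with $a>\sqrt\ell$ contribute $O(M)+o(1)$ to $\sum_x\Delta_x$. On the other sites we have $\delta^i_x/\chi_x^a=O(M)+o(1)$. Among them, those with $|x-\bar x|>N/\log^{1/4}N$ contribute $o(1)$ to $\sum_x\hat Y^2$, by \eqref{gaussdecay}. The same is true of those within distance $K\ell$ of $x_0$, for any fixed $K$. Away from $x_0$, the ratio $|a^--a^+|/a$ is close to $1$. Hence \eqref{Delta} and \eqref{deltaasy} give
\[
\sum_x\Delta_x=\Big(\frac{\operatorname{Var}_v(w)}8+o(1)\Big)\sum_{x:\,a(x)\le\sqrt\ell}Y(x)^2+o(1).
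\]
The normalization $\cE_N(t_N)=1$ forces the last sum to tend to $16$. So $\sum_x\Delta_x\to2\operatorname{Var}_v(w)$, as required.

If $\eps N\ge\log^{31}N$, then $Y\sim m_T$ on $\{a\le\sqrt\ell\}$. The last sum is then of order $M^2\min(\log\ell,\eps/\phi)$. This is of order $M^2\Lambda_N$, because $\phi/\eps\asymp j/N$ and $j=N-2k+O(R)$.
\end{proof}

\begin{lem}\label{det}
Let $T=t_N+(c+o(1))/\omega(\phi)$. Along a subsequence, every sequence of profiles started at time $0$ has an amplitude at time $T$. The profile started from $\xi^0$ has amplitude $e^{-c}$.
\end{lem}

\begin{proof}
Condition (A1) follows from $|u_t|\le2Y_t$. Let $x-\bar x=o(N)$, and write $u_T(x)=\sum_y\hp^D_T(x,y)u_0(y)$. By \eqref{kernel}, the ratio $\hp^D_T(x,y)/\hp_T(x-k)$ is at most $Ce^{\vartheta\eps|y-k|}$. It is asymptotic to $e^{\theta\eps(y-k)}$ when $y-k=O(\ell)$.

We have $|u_0(y)|\le2Z^0(k)e^{-\eps|y-k|}$, and $a(y)=o(Z^0(y))$ when $y-k=O(\ell)$. By dominated convergence,
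\[
\frac{u_T(x)}{Y_T(x)}=\frac{\sum_yz_0(y)e^{\theta\eps(y-k)}}{\sum_yZ^0(y)e^{\theta\eps(y-k)}}+o(1).
\]
The ratio on the right does not depend on $x$ and lies in $[0,1]$. Finally, $Y_T(x)\sim e^{-c}Y(x)$.
\end{proof}

Define $\nu^w=\nu[a+U_{t_N-(\log w)/\omega(\phi)}]$ for $w>0$, and $\nu^w=\pi$ for $w\le0$. If $w_N\to w\in[0,\infty)$, the profile defining $\nu^{w_N}$ has amplitude $w$. For $w>0$ this is Lemma \ref{det}, and for $w=0$ it follows because $U_t\le Y_t$ and $Y_t$ decreases in $t$. Each $\nu^w$ has an increasing density with respect to $\pi$.

\subsection{Random amplitudes}\label{sec:random}

When $\eps N$ is large, the mixing time exceeds the time horizon of Theorem \ref{core}, so we restart the process. Assume that $\eps N\ge\log^{31}N$ and $|T-t_N|\le\ell^2\log^7N$. Put
\[
s_1=\ell^2\log^{30}N,\qquad T_0=T-s_1,\qquad T_1=T-\ell^2\log^3N .
\]
For $\eta\in\Omega^{N,k}$, let $a+u^\eta$ be the profile started from $\eta$ at time $T_0$, and let
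\[
W(\eta)=u^\eta_T(\bar x)/Y(\bar x).
\]
This is an increasing function of $\eta$. Call $\eta$ \emph{tame} if its transform satisfies $Z-Z^1\le e^{\log^8N}m_{T_0}$ on $[0;N]$. Anything below a tame configuration is tame.

\begin{prop}\label{random}
\leavevmode
\begin{enumerate}
\item[(a)] The configuration $\xi^0_{T_0}$ is tame with probability tending to $1$.
\item[(b)] For each $K$, we have $\|P^\eta_{s_1}-\nu^{W(\eta)}\|\to0$ and $W(\eta)\ge-o(1)$, uniformly over tame $\eta$ with $W(\eta)\le K$.
\item[(c)] $W(\xi^0_{T_0})=(1+o(1))Z^\step_{T_1}(\bar x)/m_{T_1}(\bar x)+o(1)$, where the errors tend to $0$ in probability.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{kernel}, $U_{T_0}\le Ce^{\log^7N}m_{T_0}$. By \eqref{afacts},
\[
a-Z^1\le Ce^{-\phi(x-x_0)}\le e^{-\log^8N}m_{T_0}.
\]
Markov's inequality and a union bound give (a). For tame $\eta$ we get
\begin{equation}\label{tame}
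-e^{-\log^8N}\le u^\eta_{T_0}/m_{T_0}\le e^{\log^8N}.
\end{equation}
In particular $W\ge-o(1)$. We claim that, for $t\in[T_1,T]$ and $|x-\bar x|\le\ell\log^9N$,
\begin{equation}\label{shape}
u_t^\eta(x)=\big(W+o(1+|W|)\big)\,m_t(x).
\end{equation}
The function $y\mapsto\hp_{t-T_0}(x-y)m_{T_0}(y)/m_t(x)$ is the law of a random walk with drift started at $x$. Its variance is asymptotic to $s_1$. Its mean is within $o(\sqrt{s_1})$ of $y_*=\bar x-s_1\sinh\phi/\cosh\eps$.

Except with probability $e^{-c_0\log^{10}N}$, this walk avoids $\{0,N\}$ and ends within $\sqrt{s_1}\log^5N$ of $y_*$. By \eqref{tame}, the exceptional paths contribute $o(1)$ to $u^\eta_t(x)/m_t(x)$. For the remaining $y$, the slope $\phi(t-T_0,x-y)$ is $\phi+O(\log^5N/\sqrt{s_1})$. By \eqref{kernel}, the law at such $y$ is therefore $1+O(1/\log N)+o(1)$ times its value for $(t,x)=(T,\bar x)$. Since $u^\eta_{T_0}/m_{T_0}\ge-o(1)$, this proves \eqref{shape}.

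In the range of \eqref{shape} we have $m_t\sim Y_{t_N+t-T}$, by \eqref{Yasy}. For $|x-\bar x|>\ell\log^9N$ and $t\ge T-2s$, we have $|u_t^\eta|\le e^{\log^8N}m_t\le N^{-2}a^\vartheta$, because $\phi\le(\vartheta-c_0)\eps$. So if $W(\eta_N)\to w<\infty$, these profiles have amplitude $w$. Theorem \ref{core} and Lemma \ref{limit} now give (b).

For (c), apply Lemma \ref{conc} below on $[T_0,T_1]$. It gives $Z^0_{T_1}(\bar x)\sim a(\bar x)+u^\eta_{T_1}(\bar x)$ in probability, where $\eta=\xi^0_{T_0}$. Now use \eqref{shape}, \eqref{compare} and $a(\bar x)=o(m_{T_1}(\bar x))$.
\end{proof}

We can now finish the proof of Theorem \ref{weak}.

\begin{proof}[Proof of Theorem \ref{weak} when $\eps N>\frac14\log N$]
Let $T=t_N+c/((1-\theta^2)\gamma)$. We claim that every sequence of initial configurations $\xi$ satisfies
\begin{equation}\label{mixture}
\|P_T^\xi-\E\nu^{W^\xi}\|\to0
\end{equation}
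for some tight random variables $W^\xi$, and that $W^{\xi^0}\to e^{-c}\cW_\tau$ in law.

If $\eps N\le\log^{31}N$, then $\tau=0$. The claim follows, with deterministic $W^\xi$, from Lemma \ref{det}, Theorem \ref{core} and Lemma \ref{limit}.

Otherwise take $W^\xi=W(\xi_{T_0})\le W(\xi^0_{T_0})$. We have $\E Z^\step_{T_1}(\bar x)\sim e^{-c}m_{T_1}(\bar x)$, and $16(\eps\sigma)^3\to\tau$ for $r=bT_1$. The claim follows from Propositions \ref{random} and \ref{stepprop}(a).

The mixture in \eqref{mixture} has an increasing density, so the set $\mathcal S$ where it exceeds $\pi$ is increasing. By monotonicity,
\[
\|P_T^\xi-\pi\|=P_T^\xi(\mathcal S)-\pi(\mathcal S)+o(1)\le\|P_T^{\xi^0}-\pi\|+o(1).
\]
Hence $d^{N,k}(T)=\|\E\nu^{W^{\xi^0}}-\pi\|+o(1)$.

By Lemma \ref{limit}, $\|\nu^{w_N}-\nu^w\|\to0$ whenever $w_N\to w$. Also, $w\mapsto\mu_w^\theta$ is continuous in total variation. We may therefore approximate the law of $W^{\xi^0}$ by laws with finite support. Lemma \ref{limit} then gives the stated limit.
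\end{proof}

\section{Tracy-Widom profile}\label{sec:strong}

This section proves Theorem \ref{strong}. Let $T$ be the time appearing in it. Put $r_0=(\sqrt k+\sqrt{N-k})^2$ and $j_0=N-2k$. Then $\theta_N=j_0/r_0$ and $r_0+j_0^2/r_0=2N$. If $r\sim r_0$ and $j=j_0+o(N)$, a direct computation gives
\begin{equation}\label{fid}
(1-\theta_N^2)N^{1/3}/(4\sigma)\to f(\alpha).
\end{equation}

\subsection{The case $b\le N^{-1/3}\log^2N$}

By \eqref{Yasy}, \eqref{Iexp} and Lemma \ref{time}, we have $bt_N=r_0+O(\ell\log^6N)$. So Section \ref{sec:random} applies. Let $W=W(\xi^0_{T_0})$, and define $X$ with $r=bT_1$ and $j=\bar x-k=j_0-\min(j_0,R)$. Since $M\asymp\Lambda_N^{-1/2}$,
\[
\log\frac{Z^\step_{T_1}(\bar x)}{m_{T_1}(\bar x)}=\log X+\eps N-\frac\eps2\Big(r+\frac{j^2}r\Big)-\frac12\log\ell+\frac12\log\Lambda_N-\omega(\phi)(T-T_1)+O(1).
\]
We linearize around $(r_0,j_0)$. The second order terms are $o(1)$, and $\eps\theta_N(j_0-j)=\frac12\theta_N\log\ell+o(1)$. The right-hand side becomes
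\[
\log X-\frac\eps2(1-\theta_N^2)(bT-r_0)-\frac{1-\theta_N}2\log\ell+\frac12\log\Lambda_N+O(1).
\]
By the choice of $T$, by $\theta_N^2\log\Lambda_N=O(1)$ and by \eqref{fid}, this equals
\[
\log X-2\eps\sigma\big(cf(\alpha)+o(1)\big).
\]
Propositions \ref{stepprop}(b) and \ref{random}(c) now give, for every fixed $K>0$,
\begin{equation}\label{dichotomy}
\Pb(W>K)\to1-F_\GUE(cf(\alpha)).
\end{equation}

\emph{Upper bound.} For every $\xi$ we have $W(\xi_{T_0})\le W$. By Proposition \ref{random} and Lemma \ref{limit},
\[
d^{N,k}(T)\le\Pb(W>K)+\sup_{w\le K}\|\mu_w^\theta-\mu_0^\theta\|+o(1).
\]
Let $N\to\infty$ and then $K\to0$.

\emph{Lower bound.} Let $\eta$ be tame with $W(\eta)>K$. Flip peaks of $\eta$ down, one at a time, until the value of $W$ is at most $K$. This eventually happens, since $W(\xi^1)\le0$. By Lemma \ref{heat}(b), one flip changes $a(\bar x)+u^\eta_T(\bar x)$ by a factor $1-O(\eps^2)$. Hence the last flip changes $W$ by $O(\eps/M)=o(1)$. We obtain a tame configuration $\eta'$ below $\eta$ with $W(\eta')\to K$.

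The set $\mathcal S=\{\nu^K>\pi\}$ is increasing, so $P^\eta_{s_1}(\mathcal S)\ge P^{\eta'}_{s_1}(\mathcal S)=\nu^K(\mathcal S)+o(1)$. Therefore
\[
d^{N,k}(T)\ge\Pb(W>K)\nu^K(\mathcal S)-\pi(\mathcal S)-o(1)\ge\Pb(W>K)-1+\|\mu_K^\theta-\mu^\theta_0\|-o(1).
\]
The Hellinger transforms in Section \ref{sec:hell} show that $\|\mu_K^\theta-\mu^\theta_0\|\to1$ as $K\to\infty$. With \eqref{dichotomy}, this finishes the proof in this case. \qed

\subsection{The case $b>N^{-1/3}\log^2N$}

Now $bT=r_0+cN^{1/3}+o(N^{1/3})$. Let $n=\lceil3(\log N)/\eps\rceil$. Then $n=o(N^{1/3})$, and $\eps n\le5\log N$ because $q\ge N^{-3}$. Let $\cG$ be the set of configurations with no particle in $[1;x_0-n]$ and no hole in $(x_0+n;N]$. This set is decreasing, and $\pi(\cG)\to1$ by \eqref{tail}.

Two configurations in $\cG$ satisfy $\sum_x|Z-Z'|\le CN^{11}$, and any two distinct configurations satisfy $\sum_x|Z-Z'|\ge b$. By \eqref{kato}, the expectation of this sum decays at rate at least $\omega(0)\ge b^2/2$. So, with probability tending to $1$, two processes started in $\cG$ coalesce within time $s_2=30b^{-2}\log N=o(N^{1/3}/b)$. Consequently
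\begin{equation}\label{Gbounds}
1-P^{\xi^0}_T(\cG)-o(1)\le d^{N,k}(T)\le1-P_{T-s_2}^{\xi^0}(\cG)+o(1).
\end{equation}

Let $t\in\{T-s_2,T\}$, and let $\cN$ count the particles of the step process to the right of $x_0$ at time $t$. By \eqref{fid}, $n_*=k+(cf(\alpha)+o(1))\sigma$. Since $\log(1-Q)=o(\eps\sigma)$, Proposition \ref{stepprop}(b) gives $\Pb(\cN\ge k+O(n))\to F_\GUE(cf(\alpha))$. By \eqref{Gbounds}, Theorem \ref{strong} follows from the next statement.

\begin{prop}
$\Pb(\cN\ge k+2n)-o(1)\le P_t^{\xi^0}(\cG)\le\Pb(\cN\ge k-n)$.
\end{prop}

\begin{proof}
The upper bound follows from $Z_t^0\ge Z_t^\step$. For the lower bound we use the Mallows randomization of \cite{BN}.

Let $\eta_t$ be ASEP on $[1-N';N+N']$ started from $\mathbf 1_{[1-N';k]}$, where $N'\to\infty$ for fixed $N$. Mark $k$ of its particles, so that the marks read from left to right have law $\pi_{N'+k,k}$. Give marked particles priority over unmarked ones. The marked particles then form an ASEP $\eta'_t$. Given the trajectory of $\eta$, the sequence of marks undergoes nearest neighbor ASEP updates, each of which preserves $\pi_{N'+k,k}$. So at time $t$ the marks still have this law, and they are independent of $\eta_t$.

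In the same way, fill $N'$ of the holes of $\eta'_0$ with second class particles, according to $\pi_{N+2N'-k,N'}$. Both classes together form an ASEP $\eta''_t$. At time $t$ the filled holes of $\eta'_t$ again have this law, independently of $\eta'_t$.

Give $\eta''$ the height function $h''(x)=-x+2\sum_{y\le x}\eta''(y)$. The $k$ particles of $\eta'_0$ lie at sites $\le k$, so $h''_0$ lies above the height function of $\xi^0$ on $[0;N]$. Moreover $h''(0)\ge0$ and $h''(N)\ge2k-N$ at all times. Hence $\eta''_t$ can be coupled to lie above $\xi^0_t$.

Suppose that $\eta_t$ has at least $k+2n$ particles to the right of $x_0$. Then at least $k+n$ of them are to the right of $x_0+n$. By \eqref{tail}, with probability $1-o(1)$ the process $\eta'_t$ has no particle at sites $\le x_0+n$. These sites are then its $N'+x_0+n$ leftmost holes. By \eqref{tail} again, with probability $1-o(1)$ the process $\eta''_t$ has no particle at sites $\le x_0-n$ and no hole at sites $>x_0+n$. This forces $\xi^0_t\in\cG$.
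\end{proof}

\section{Proof of Theorem \ref{core}}\label{sec:core}

\subsection{Idea of the proof}

Write $\nu_t=\nu[z_t]$ and $\bar\nu_t=\bar\nu[z_t]$. At time $T-s$ we start a second process from $\nu_{T-s}$. In Section \ref{sec:evol} we show that its law stays close to $\nu_t$. At time $T-s$, the two processes differ by the size of the fluctuations, up to powers of $\log N$. The heat flow reduces this difference by a factor $e^{-c_0\sqrt{\log N}}$, which beats every power of $\log N$. In Section \ref{sec:coal} we show that the remaining difference disappears within time $\ell^2$.

We first collect some consequences of the hypothesis, valid for $t\in[T-s,T]$. Note that $\ell\ge N^{1/4}$ and
\begin{equation}\label{Ubar}
\bar U_t\le CLe^{C(T-t)/\ell^2}\ell^{-1/2}(1+a/\sqrt\ell)^\vartheta,\qquad Le^{Cs/\ell^2}=N^{o(1)}.
\end{equation}
In particular $z_t\sim a$. Lemma \ref{heat}(a) gives $|u_t^\pm|+\ell|\nabla u_t^\pm|\le C\bar U_t$. Put $\bar\chi=a^{-2}+\bar U_t/a$. Writing $\rho$ and $J$ in terms of $z^\pm$, and using that $J=0$ when $u=0$, we obtain
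\begin{equation}\label{rhobounds}
\chi\le C\bar\chi,\qquad|\nabla\rho|\le\frac{C\bar\chi}\ell,\qquad|J|\le\frac{C\bar U_t}{a\ell},\qquad\chi\asymp a^{-2}\ \text{ where }a\bar U_t\le c_0 .
\end{equation}
Thus $\sum_x\chi_x\asymp\ell$. By \eqref{mean} and \eqref{llt}, $\bar\nu_t(\Omega^{N,k})\asymp\ell^{-1/2}$.

Suppose that $\varphi\ge0$ does not depend on some set of $c_0\ell$ sites within distance $\ell$ of $x_0$. Applying \eqref{llt} to those sites gives
\begin{equation}\label{AC}
\nu_t(\varphi)\le C\bar\nu_t(\varphi).
\end{equation}

\subsection{Concentration}

The next lemma does not use the hypothesis on $u$.

\begin{lem}\label{conc}
Let $\eps\le N^{-1/4}$ and $t\le L\ell^2$, and start from any $\xi\in\Omega^{N,k}$. There is an event $\cG$, determined by the process up to time $t$, whose probability tends to $1$ uniformly in $\xi$ and on which $|Z_t/z_t-1|\le\eps^{1/4}$. Moreover,
\[
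\E\big[(Z_t(x)-z_t(x))^2;\cG\big]\le C\eps^2\ell L\,z_t(x)\min_\pm\big(z_t^\pm(x)+z_t^\pm(x+1)\big).
\]
\end{lem}

\begin{proof}
Let $\mathfrak t$ be the first time $v$ at which $Z_v(y)\ge2z_v(y)$ for some $y$. Consider the martingale $\mathcal M_v=\E[Z_t(x)\mid\xi_v]$, stopped at $\mathfrak t$. A flip at $y$ changes it by at most $C\eps\,\hp^D_{t-v}(x,y)Z_v(y)\le C\eps z_t(x)$. By Lemma \ref{heat}(b), its predictable quadratic variation is at most
\begin{equation}\label{QV}
C\eps^2z_t(x)\int_0^{t\wedge\mathfrak t}\big(\eps+(t-v)^{-1/2}\big)\sum_y\hp^D_{t-v}(x,y)Z_v(y)\mathbf 1_{\xi_v(y)\ne\xi_v(y+1)}\,dv .
\end{equation}
This is at most $C\eps^2\ell Lz_t(x)^2\le C\eps Lz_t(x)^2$. By Freedman's inequality,
\[
|\mathcal M_{t\wedge\mathfrak t}/z_t(x)-1|\le\eps^{1/4}
\]
except with probability $2\exp(-c_0\eps^{-1/2}/L)$.

Take a union bound over $x$, and over the final times in a grid of mesh at most $1/10$ that ends at $t$. Suppose that $\mathfrak t\le t$, with $Z_{\mathfrak t}(y)\ge2z_{\mathfrak t}(y)$. The martingale belonging to $y$ and to the next grid time $t'$ is then at least $e^{-1/10}Z_{\mathfrak t}(y)\ge\frac32z_{t'}(y)$, which is excluded. This defines $\cG$ and proves the first claim.

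For the second claim we take the expectation of \eqref{QV}. For either sign,
\[
Z(y)\mathbf 1_{\xi(y)\ne\xi(y+1)}\le C\big(Z^\pm(y)+Z^\pm(y+1)\big).
\]
Extend $z$ to $-1$ and $N+1$ by requiring $\hH z=0$ at $0$ and $N$. The extension still satisfies $|\nabla\log z|\le\eps$. So $z^\pm(y)+z^\pm(y+1)$ is nonnegative on $[0;N]$, and it solves the heat equation in the interior. Hence
\[
\sum_y\hp^D_{t-v}(x,y)\big(z_v^\pm(y)+z_v^\pm(y+1)\big)\le z_t^\pm(x)+z_t^\pm(x+1),
\]
and the claim follows.
\end{proof}

\subsection{Evolution of product measures}\label{sec:evol}

\begin{prop}\label{evol}
Let $\xi'$ be ASEP started at time $T-s$ from $\nu_{T-s}$. Then the total-variation distance between the law of $\xi'_t$ and $\nu_t$ tends to $0$, uniformly in $t\in[T-s,T]$.
\end{prop}

\begin{proof}
Put $\hat\xi_x=(\xi(x)-\rho_x)/\chi_x$ and
\[
\psi_x=\frac{(1-\xi(x))\xi(x+1)}{(1-\rho_x)\rho_{x+1}}-\frac{\xi(x)(1-\xi(x+1))}{\rho_x(1-\rho_{x+1})}=\hat\xi_{x+1}-\hat\xi_x+(\rho_{x+1}-\rho_x)\hat\xi_x\hat\xi_{x+1}.
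\]
Then $\bar\nu_t\cL=\bar\nu_t\sum_xJ_x\psi_x$ and $\partial_t\bar\nu_t=\bar\nu_t\sum_x\dot\rho_x\hat\xi_x$. Let $\cc_x=J_x(\rho_{x+1}-\rho_x)$. By \eqref{current},
\[
\dot\rho_x=J_{x-1}-J_x+\frac{b\,\cc_{x-1}}{q+b\rho_{x-1}}.
\]
Therefore $\bar\nu_t\cL-\partial_t\bar\nu_t=\bar\nu_tV_t$, where
\[
V_t=\sum_x\cc_x\Big(\hat\xi_x-\frac b{q+b\rho_x}\Big)\hat\xi_{x+1}.
\]

Let $\tilde\nu_t$ be $\sqrt\ell$ times the restriction of $\bar\nu_t$ to $\Omega^{N,k}$. Its mass is of order $1$, and it satisfies \eqref{AC}. Fix a final time $t_1\le T$ and a function $\varphi$ with values in $[0,1]$, and let $g_t=e^{(t_1-t)\cL}\varphi$. With $\Gamma(g)=\cL g^2-2g\cL g$,
\begin{equation}\label{duhamel}
\frac d{dt}\tilde\nu_t(g_t)=-\tilde\nu_t(V_tg_t),\qquad\frac d{dt}\tilde\nu_t(g_t^2)=\tilde\nu_t(\Gamma(g_t))-\tilde\nu_t(V_tg_t^2).
\end{equation}
It suffices to show that $\int_{T-s}^{t_1}|\tilde\nu_t(V_tg_t)|\,dt\to0$, uniformly in $\varphi$ and $t_1$. Indeed, the choice $\varphi=1$ then shows that the mass of $\tilde\nu_t$ changes by $o(1)$.

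In the rest of the proof, $\lesssim$ hides factors $N^{o(1)}$. Thus $s\lesssim\ell^2$. Let $n=\ell^{1/4}$ and $\cD=\{x\le N-n:a(x)\le\ell^{1/4}\}$. By \eqref{rhobounds}, $|\cc_x|\le C\ell^{-2}\bar\chi\bar U_t/a$. With \eqref{Ubar}, this gives
\begin{equation}\label{cbounds}
\sum_x|\cc_x|\lesssim\ell^{-3/2},\qquad\sum_{x\notin\cD}|\cc_x|\lesssim\ell^{-9/4},\qquad\sum_{x\in\cD}\frac{\cc_x^2}{\chi_x^2}\lesssim\ell^{-4}.
\end{equation}
We have $\bar\nu_t(|\hat\xi_x|)=2$. By \eqref{AC} and \eqref{duhamel}, it follows that $\int\tilde\nu_t(\Gamma(g_t))\,dt\lesssim\ell^{1/2}$. It also follows that the linear part of $V_t$, and the terms with $x\notin\cD$, contribute $\lesssim\ell^{-1/4}$ to the integral we have to bound.

We write the remaining part of $V_t$ as
\[
\sum_{x\in\cD}\cc_x\hat\xi_x\hat\xi_{x+1}=\frac1n\sum_{x\in\cD}\sum_{i=1}^n\cc_x\hat\xi_x\hat\xi_{x+i}+\sum_y\Xi_y(\rho_{y+1}-\rho_y)\hat\xi_y\hat\xi_{y+1}-\sum_y\Xi_y\psi_y,
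\]
where $\Xi_y=\sum_{i=1}^{n-1}(1-\frac in)\cc_{y-i}\hat\xi_{y-i}\mathbf 1_{y-i\in\cD}$. Within distance $n$ of $\cD$ we have $\chi\asymp a^{-2}$.

The terms of the first sum are orthogonal under $\bar\nu_t$. Split this sum into $x\le x_0$ and $x>x_0$, so that \eqref{AC} applies to each half. By \eqref{cbounds}, its $L^1(\tilde\nu_t)$ norm is $\lesssim\ell^{-2}n^{-1/2}$. The $L^1(\tilde\nu_t)$ norm of the second sum is at most $Cn\ell^{-1}\sum_x|\cc_x|\lesssim\ell^{-9/4}$. After integration in time, these two sums contribute $\lesssim\ell^{-1/8}$.

For the third sum, let $\nabla_yg$ be the change in $g$ when the sites $y,y+1$ are exchanged. Since $\Xi_y$ does not depend on these two sites,
\[
\tilde\nu_t(g_t\Xi_y\psi_y)=\tilde\nu_t\Big(\Xi_y\,\nabla_yg_t\,\frac{\xi(y)(1-\xi(y+1))}{\rho_y(1-\rho_{y+1})}\Big).
\]
By the Cauchy-Schwarz inequality, \eqref{AC} and \eqref{cbounds}, the third sum contributes at most
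\[
C\Big(\int\tilde\nu_t(\Gamma(g_t))\,dt\Big)^{1/2}\Big(\int\sum_y\frac{\bar\nu_t(\Xi_y^2)}{\chi_y}\,dt\Big)^{1/2}\lesssim\ell^{1/4}\big(\ell^2n\ell^{-4}\big)^{1/2}=\ell^{-5/8}.\qedhere
\]
\end{proof}

\subsection{Coalescence}\label{sec:coal}

Couple the process $\xi_t$ with the process $\xi'_t$ of Proposition \ref{evol} from time $T-s$ on. Put $D_t=|Z_t-Z'_t|$, $\mathcal A_t=\sum_xD_t(x)$ and $T'=T-\ell^2$.

\begin{lem}\label{area}
With probability tending to $1$, we have $\mathcal A_{T'}\le\eps\ell^{3/2}e^{-c_0\sqrt{\log N}}$.
\end{lem}

\begin{proof}
We first work at time $T-s$. Let $x\le x_0$. Under $\bar\nu_{T-s}$, the ratio $Z'(x)/z(x)$ is a product over $y\le x$ of independent factors, each with mean $1$ and variance $O(\eps^2\chi_y)$. For $x>x_0$, on $\Omega^{N,k}$, it is the product of the inverse factors over $y>x$. These have mean $1+O(\eps^2\chi_y)$ and variance $O(\eps^2\chi_y)$.

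In both cases the sum of $\chi_y$ over the sites involved is at most $C\ell\bar\chi(x)$, because $\bar\chi$ decays exponentially away from $x_0$ on the scale $1/\eps$. By \eqref{AC}, we get $\E|Z'(x)-z(x)|\le C\eps a(x)\sqrt{\ell\bar\chi(x)}$. Together with Lemma \ref{conc},
\[
\E[D_{T-s};\cG]\le C\eps\sqrt{\ell L}\,\Big(1+\sqrt{a\bar U_{T-s}}\Big).
\]
By \eqref{kato}, $\E[D_{T'};\cG]$ is bounded by the Dirichlet evolution of the right-hand side for the time $s-\ell^2$.

In case (I) we have $a\bar U\le1$, and the evolution of a constant gains a factor $Ce^{-\gamma s}$. In case (II), the constant gains a factor $Ce^{-\omega(0)s}$. The first term of $\bar U$ contributes two exponentials in $x$, with rates $\psi=(\pm\eps-\phi)/2$. Since $\omega$ is strictly concave, $\omega(\pm\eps)=0$ and $\phi\le\vartheta\eps$, we have $\omega(\psi)\ge\frac12\omega(\phi)+c_0\eps^2$. So these exponentials evolve into at most $Ce^{-c_0\eps^2s}\sqrt{a\bar U_{T'}}$. The second term of $\bar U$ contributes at most $CN^{-1/2}a^{(1+\vartheta)/2}$.

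Let $\mathcal R=\{x:a(x)\le\sqrt\ell\,L^{2/(1-\vartheta)}\}$. In both cases, \eqref{Ubar} now gives
\[
\E[D_{T'}(x);\cG]\le\eps\sqrt\ell\,e^{-c_0\sqrt{\log N}}\qquad\text{for }x\in\mathcal R .
\]
The set $\mathcal R$ has at most $C\ell\log N$ points.

It remains to treat $x\notin\mathcal R$. By \eqref{Ubar}, at time $T'$ we have $\sum_{x\notin\mathcal R}\bar\chi(x)\le C/L$. For $x\le x_0$ we have $\Pb(\xi_{T'}(x)=1)\le2z^+_{T'}(x)/a(x-1)\le C\bar\chi(x)$, and the same bound holds for holes when $x>x_0$. By \eqref{AC}, these bounds also hold under $\nu_{T'}$. So, by Proposition \ref{evol}, with probability tending to $1$ both processes agree with $\xi^1$ outside $\mathcal R$, and $D_{T'}$ vanishes there. Markov's inequality finishes the proof.
\end{proof}

Call a height function \emph{regular} if every interval $\mathcal I$ on which it is monotone satisfies $|\mathcal I|\le L^6\max_{\mathcal I}a^2$. We claim that, uniformly in $t\in[T',T]$, the height function $h'_t$ is regular with probability tending to $1$.

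If $\max_{\mathcal I}a\ge\sqrt\ell/L^2$, the required bound is automatic, since $|\mathcal I|\le C\ell\log(e\max_{\mathcal I}a)$. Otherwise $\chi\asymp a^{-2}$ on $\mathcal I$, by \eqref{Ubar} and \eqref{rhobounds}. The $\nu_t$-probability that the height function is monotone on $\mathcal I$ is then at most $C\sqrt\ell\exp(-c_0|\mathcal I|/\max_{\mathcal I}a^2)$. A union bound and Proposition \ref{evol} prove the claim. In particular, the expected amount of time in $[T',T]$ at which $h'_t$ is not regular is $o(\ell^2)$.

\begin{proof}[Proof of Theorem \ref{core}]
By Proposition \ref{evol}, it suffices to show that $\Pb(\mathcal A_T=0)\to1$.

Each clock changes $D$ at no more than one point. Let $\mathcal V$ be the sum, over all clocks, of the rate times the square of this change. We first show that
\begin{equation}\label{Vlower}
\mathcal V\ge c_0\eps^2L^{-6}\,|\operatorname{supp}D|\qquad\text{when }h'\text{ is regular}.
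\end{equation}
Let $\mathcal I$ be a maximal interval in $\operatorname{supp}D$. On $\mathcal I$, one height function lies strictly above the other. Every peak in $\mathcal I$ of either function flips independently of the other function. It therefore contributes to $\mathcal V$ at least $c_0\eps^2$ times the square of the corresponding transform.

The upper function attains its maximum over $\mathcal I$ at a peak, and this peak contributes at least $c_0\eps^2\max_{\mathcal I}Z'^2$. Cut $\mathcal I$ into intervals on which $h'$ is monotone. Since $a\le2Z'$, each has length at most $4L^6Z'(x)^2$, where $x$ is its highest point. This point is a peak of $h'$ or an end of $\mathcal I$. Summing these bounds gives \eqref{Vlower}.

Next, let $\mathcal B=\langle D,GD\rangle$. Since $0\le G\le C\ell$, inequality \eqref{kato} gives
\begin{equation}\label{energy}
\cL\mathcal A\le0,\qquad 0\le\mathcal B\le C\ell\mathcal A^2,\qquad\cL\mathcal B\le-2\|D\|_2^2+C\ell\,\mathcal V .
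\end{equation}
A flip at $x$ changes $D(x)$ only if the heights differ at one of $x-1,x,x+1$, and then by at most a constant times the value of $D$ there. So one jump multiplies $\mathcal A$ by at most a constant. Also, $\mathcal A\ge c_0\eps$ unless $\mathcal A=0$.

A \emph{stage at level} $\mathsf m$ starts with $\mathcal A\le\mathsf m$. It ends when $\mathcal A\le\mathsf m/2$, when $\mathcal A\ge L^2\mathsf m$, or at time $T$. We say that it fails in the second case. Since $\mathcal A$ is a supermartingale, this has probability at most $L^{-2}$.

During a stage we have $\mathcal A\le CL^2\mathsf m$, and therefore $\cL(CL^2\mathsf m-\mathcal A)^2\ge\mathcal V$. Together with \eqref{energy}, this bounds the integrals over the stage:
\[
\E\int\mathcal V\,dt\le CL^4\mathsf m^2,\qquad\E\int\|D\|_2^2\,dt\le C\ell L^4\mathsf m^2 .
\]
At the times of the stage when $h'$ is regular, \eqref{Vlower} gives
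\[
\mathsf m/2\le\mathcal A\le|\operatorname{supp}D|^{1/2}\|D\|_2\le CL^3\eps^{-1}\mathcal V^{1/2}\|D\|_2 .
\]
By the Cauchy-Schwarz inequality, the expected amount of such time is at most $CL^7\mathsf m\sqrt\ell/\eps$.

Start at time $T'$ with the level given by Lemma \ref{area}, and halve the level after each stage. After $O(\log N)$ stages the level is below $c_0\eps$, which forces $\mathcal A=0$. Since $L\ge\log N$, with probability tending to $1$ no stage fails. The expected total time during the stages at which $h'$ is regular is at most $CL^7\ell^2e^{-c_0\sqrt{\log N}}=o(\ell^2)$. The expected time at which it is not regular is also $o(\ell^2)$. Hence, with probability tending to $1$, all stages are completed before time $T=T'+\ell^2$.
\end{proof}

\end{document}
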